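\documentclass[a4paper,12pt]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\prt}{\partial}
\newcommand{\ME}{\mathrm{ME}}
\newcommand{\CE}{\mathrm{CE}}
\newcommand{\alt}{\mathrm{alt}}
\newcommand{\eqd}{\stackrel{d}{=}}
\newcommand{\gb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\def\F{{\mathcal F}}
\def\A{{\mathcal A}}
\def\B{{\mathcal B}}
\def\Si{{\mathcal S}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}

\title{{\Large\bf Superpositions of beta-ensembles and hard edge for rational beta}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Every second point in a superposition of two independent $\beta=1$ ensembles forms a $\beta=2$ ensemble. We extend this theorem of Dyson, Gunson, Forrester and Rains to all rational $\beta$. If independent ensembles with indices $2p/(p+q)$ and $2q/(p+q)$ are superimposed, then every $(p+q)$-th point of the result has the same joint law as every $q$-th point of the ensemble with $\beta=2p/q$. This holds for circular, Jacobi, Laguerre and Gaussian ensembles, and in the hard edge, soft edge and bulk limits. In particular, for every even $\beta$ the hard edge and Tracy-Widom distributions are finite bilinear combinations of gap probabilities at two indices adding up to $2$. We also prove that for circular ensembles there are no other identities of this form, whatever the number of ensembles superimposed.
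\end{abstract}

\section{Introduction}

The beta-ensemble $\ME_{\beta,n}(w)$ with weight $w$ consists of $n$ random points on the line with joint density
$$
\frac1Z\prod_{i<j}|x_i-x_j|^{\beta}\prod_{k=1}^n w(x_k). \eqno(1.1)
$$
The circular ensemble $\CE_{\beta,n}$ is defined by the same formula on the unit circle, with $w=1$. For $\beta=1,2,4$ the local statistics are given by determinants, Pfaffians and Painlev\'e functions~\cite{F2010}. For general $\beta$ they are described by random operators and diffusions~\cite{RRV,RR08,KS}. At the hard edge, for instance, the distribution of the smallest eigenvalue with spike parameter $x$ solves the Fokker-Planck (FP) equation~\cite{RR08,RR12}
$$
\left(\prt_{\mu}+\frac{2}{\beta}x^2\prt_{xx}+\Big(\big(a+\tfrac{2}{\beta}\big)x-x^2-e^{-\mu}\Big)\prt_x\right)\F^H=0, \eqno(1.2)
$$
which is a quantum Painlev\'e III equation. The unspiked distribution corresponds to $x\to\infty$.

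It is natural to ask how much of the exact structure present at $\beta=1,2,4$ survives for other $\beta$. Rumanov~\cite{R1} tied eq.~(1.2) to Lax pairs for classical Painlev\'e III at $\beta=2$ and $4$, as Bloemendal and Vir\'ag~\cite{BV} had done at the soft edge with Painlev\'e II. The Lax pair approach was later developed for even $\beta$, mainly $\beta=6$~\cite{R2,GIKM,IP}. Recent results include formulas for the bulk correlation functions~\cite{AN} and a characterization of the bulk and soft edge limits by loop equations for rational $\beta$~\cite{BH}.

Here we consider another part of the classical structure, namely the identities which tie the three classical values to each other. Let $\cup$ denote the superposition of independent point sets. Let $\alt_m$ denote the operation of keeping every $m$-th point, where one of the $m$ possible choices is made uniformly at random. Then
$$
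\alt_2(\CE_{1,N}\cup\CE_{1,N})\eqd\CE_{2,N},\qquad \alt_2(\CE_{1,2N})\eqd\CE_{4,N}. \eqno(1.3)
$$
The first identity was conjectured by Dyson~\cite{Dy} and proved by Gunson~\cite{Gu} in 1962. The second is due to Mehta and Dyson~\cite{MD}. Forrester and Rains~\cite{FR} found their versions on the line. These identities explain why the same Painlev\'e function governs the gap probabilities for all three values of $\beta$.

Forrester~\cite{F09} extended the second identity to $\alt_p(\CE_{2/p,pN})\eqd\CE_{2p,N}$. The first one rests on a factorization of a sum of products of Vandermonde determinants and, as far as we know, has had no analogue at other values of $\beta$. We show that it is the simplest member of a family with one member for each rational $\beta$.

\medskip
{\bf Remark.} The parameters of this family were suggested by conformal field theory, where $\beta=2p/q$ corresponds to the central charge of the $(p,q)$ minimal model. Bershtein, Feigin and Litvinov~\cite{BFL} interpreted the blowup equations of Nakajima and Yoshioka~\cite{NY} as a relation between the $(p,q)$ theory and the product of the $(p,p+q)$ and $(p+q,q)$ theories. Our theorems can be viewed as a probabilistic counterpart of that relation, but the proofs use neither conformal blocks nor blowup equations. The idea of evaluating an integral of this kind by showing that its monodromy disappears at a root of unity comes from~\cite{F09}.

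\section{Main results}

Throughout, $p$ and $q$ are positive integers and
$$
M=p+q,\qquad \beta=\frac{2p}{q},\qquad \beta_1=\frac{2p}{M},\qquad \beta_2=\frac{2q}{M}. \eqno(2.1)
$$
We write $\kappa=\beta/2$ and $\kappa_i=\beta_i/2$, so that $\kappa_1+\kappa_2=1$.

\begin{theorem}
For every $N\ge1$,
$$
\alt_M\big(\CE_{\beta_1,qN}\cup\CE_{\beta_2,pN}\big)\eqd\alt_q\big(\CE_{\beta,qN}\big). \eqno(2.2)
$$
Moreover, given the positions of the points kept on the left-hand side, each of them comes from the first ensemble with probability $q/M$, independently of the others.
\end{theorem}

For $q=1$ the right-hand side is the whole ensemble with $\beta=2p$. Thus $\beta=4$ is obtained from $4/3$ and $2/3$, and $\beta=6$ from $3/2$ and $1/2$. The case $p=q=1$ is the first identity in (1.3). Since the left-hand side of (2.2) is symmetric in $p$ and $q$, the theorem also contains the second identity and its extension in~\cite{F09}.

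For points $x_1\le x_2\le\dots$ on the line, let $D_m$ be the operation of keeping $x_m,x_{2m},\dots$.

\begin{theorem}
Let $\sigma>-1-\min(\kappa_1,\kappa_2)$ and $\rho>-1$. Let $w_1,w_2,w$ be the Jacobi, Laguerre or Gaussian weights in one row of the table
$$
\begin{array}{c|c|c|c}
 & w_1 & w_2 & w\\ \hline
(0,1) & x^{\sigma+\kappa_1}(1-x)^{\rho+2\kappa_1} & x^{\sigma+\kappa_2}(1-x)^{\rho} & x^{(1+\kappa)\sigma+2\kappa}(1-x)^{(1+\kappa)\rho+2\kappa}\\
(0,\infty) & x^{\sigma+\kappa_1}e^{-x} & x^{\sigma+\kappa_2}e^{-x} & x^{(1+\kappa)\sigma+2\kappa}e^{-(1+\kappa)x}\\
\mathbb R & e^{-x^2} & e^{-x^2} & e^{-(1+\kappa)x^2}
\end{array}
$$
Then for every $N\ge2$,
$$
D_M\big(\ME_{\beta_1,qN-1}(w_1)\cup\ME_{\beta_2,pN}(w_2)\big)\eqd D_q\big(\ME_{\beta,qN-1}(w)\big), \eqno(2.3)
$$
and the last statement of Theorem 1 holds here as well.
\end{theorem}

{\bf Remark.} The simplest instance is the Gaussian case with $q=1$, $N=2$. It implies that exactly half of the points of $\ME_{2/(p+1),2p}(e^{-x^2})$ lie below $s$ with probability $e^{-ps^2}/\sqrt{p+1}$.

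\medskip
We now pass to large $N$. The following limits exist in law for every $\beta>0$.
\begin{itemize}
\item For $a>-1$ and the weight $x^{\beta(a+1)/2-1}e^{-\beta x/2}$, any fixed number of the smallest points $nx_i$ converge jointly~\cite{RR08}. The limit is the hard edge process $\B_{\beta,a}$.
\item For the weight $e^{-\beta x^2/4}$, any fixed number of the largest points $n^{1/6}(x_i-2\sqrt n)$ converge jointly~\cite{RRV}. The limit is the soft edge process $\A_\beta$. Its top point has the Tracy-Widom distribution $F_\beta$.
\item For the points $e^{i\theta_j}$ of $\CE_{\beta,n}$, $|\theta_j|\le\pi$, the point process $\{n\theta_j\}$ converges~\cite{KS}. The limit is the bulk process $\Si_\beta$.
\end{itemize}

\begin{theorem}
For $\nu>-1/\max(p,q)$,
$$
D_M\big(p^2\B_{\beta_1,q\nu}\cup q^2\B_{\beta_2,p\nu}\big)\eqd D_q\big(p^2\B_{\beta,q\nu}\big). \eqno(2.4)
$$
At the soft edge, with points counted from the top, and in the bulk,
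$$
D_M\big(p^{2/3}\A_{\beta_1}\cup q^{2/3}\A_{\beta_2}\big)\eqd D_q\big(p^{2/3}\A_{\beta}\big), \eqno(2.5)
$$
$$
\alt_M\big(p\Si_{\beta_1}\cup q\Si_{\beta_2}\big)\eqd\alt_q\big(p\Si_\beta\big). \eqno(2.6)
$$
\end{theorem}

Let $E^H_{\beta,a}(k;s)$ be the probability that $\B_{\beta,a}$ has exactly $k$ points in $[0,s]$. The law of the $j$-th point in (2.4) gives the bilinear relations
$$
\sum_{k<jq}E^H_{\beta,q\nu}(k;s)=\sum_{k_1+k_2<jM}E^H_{\beta_1,q\nu}(k_1;s)\,E^H_{\beta_2,p\nu}(k_2;\kappa^2s),\qquad j\ge1. \eqno(2.7)
$$
For $q=j=1$ the left-hand side is the unspiked distribution determined by eq.~(1.2) at $\beta=2p$. For $p=2$ it is known in terms of Painlev\'e III~\cite{F2010,R1}, so (2.7) is then a Painlev\'e III evaluation of a combination of gap probabilities at $\beta=4/3$ and $2/3$. Similarly, if $E^S_\beta(k;s)$ is the probability that $\A_\beta$ has exactly $k$ points above $s$, then
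$$
F_{2p}(s)=\sum_{k_1+k_2\le p}E^S_{2p/(p+1)}(k_1;s)\,E^S_{2/(p+1)}(k_2;p^{2/3}s). \eqno(2.8)
$$

The last theorem shows that the list in Theorem 1 is complete. In its statement we do not assume (2.1).

\begin{theorem}
Let $r\ge2$, let $n_1,\dots,n_r,q$ be positive integers with $M=\sum n_i$, and let $\beta,\beta_1,\dots,\beta_r>0$. The identity
$$
\alt_M\big(\CE_{\beta_1,n_1N}\cup\dots\cup\CE_{\beta_r,n_rN}\big)\eqd\alt_q\big(\CE_{\beta,qN}\big) \eqno(2.9)
$$
holds for all $N$ if and only if $r=2$, the number $p=\beta q/2$ is an integer, and (2.9) is (2.2) up to the order of the two ensembles.
\end{theorem}

The proofs are organized as follows. In section 3 we introduce two integrals which represent the two sides of our identities, and find their behavior at large and small scale $\Lambda$. In section 4 we show that, after normalization, they are Laurent polynomials in $\Lambda$. In section 5 this gives their equality for $q=1$, and we reach all $p,q$ by continuation in the numbers of particles. Theorems 1 and 2 are derived in section 6, Theorem 3 in section 7 and Theorem 4 in section 8. Section 9 contains conclusions.

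\section{Cluster integrals}

\subsection{Definitions}

Fix $N\ge1$, numbers $\sigma_0,\dots,\sigma_N\ge0$, and numbers
$$
\tau_0=\tfrac12,\qquad \tau_1,\dots,\tau_N\in\{0,1\}.
$$
Let $a_0<\dots<a_N$ and $a_{N+1}=\infty$. A {\it mixed configuration} consists of the {\it marked} points $a_0,\dots,a_N$ and of $M-1$ {\it free} points in each interval $(a_j,a_{j+1})$, $0\le j\le N$. Every point $x$ has a type $\tau_x$ and a charge $\sigma_x$. For $a_j$ they are $\tau_j$ and $\sigma_j$. A free point has charge $0$ and type $1$ or $0$, which stand for the first and the second ensemble. Put
$$
e(x,y)=2\kappa_1\tau_x\tau_y+2\kappa_2(1-\tau_x)(1-\tau_y)+\sigma_x+\sigma_y\ \ge0.
$$
Since $\kappa_1+\kappa_2=1$, this can be rewritten as
$$
e(x,y)=2\kappa_1\kappa_2+2(\tau_x-\kappa_2)(\tau_y-\kappa_2)+\sigma_x+\sigma_y. \eqno(3.1)
$$
Define
$$
I(a)=\sum\int\prod_{x<y}(y-x)^{e(x,y)}\prod_xe^{-x}. \eqno(3.2)
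$$
The products run over all points, and the integral is over the ordered free points. The sum is over the types of the free points, subject to $\sum_x\tau_x=(N+1)q+\frac12$, where the marked points are counted too.

A {\it pure configuration} has $q-1$ free points in each interval and no types. Its integral $\tilde I(a)$ is defined as in (3.2), with the exponents $2\kappa+(1+\kappa)(\sigma_x+\sigma_y)$ and the weight $e^{-(1+\kappa)x}$. A tilde will always refer to the pure case.

We also need the compact versions $I_0(a)$ and $\tilde I_0(a)$. They are defined in the same way, but without the exponential weight and without free points in $(a_N,\infty)$. In $I_0$ the constraint on types is $\sum_x\tau_x=Nq+\frac12$.

The {\it cluster} $C_j$ consists of $a_j$ and the free points in $(a_j,a_{j+1})$. Let
$$
l_j=\sum_{x\in C_j}(\tau_x-\kappa_2)=\sum_{x\in C_j}\tau_x-q,\qquad \gamma_{jk}=2pq+M(\sigma_j+\sigma_k).
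$$
Then $l_j\in\tau_j+\mathbb Z$ and $\sum l_j=\frac12$. By (3.1), the exponents between $C_j$ and $C_k$ add up to $\gamma_{jk}+2l_jl_k$. In the pure case they add up to $\gamma_{jk}$.

Fix $u_0<\dots<u_N$, write $u_{jk}=u_k-u_j$, and for $\Lambda>0$ put
$$
G(\Lambda)=I(\Lambda u)\,e^{M\Lambda\sum u_j}\prod_{j<k}(\Lambda u_{jk})^{-\gamma_{jk}}. \eqno(3.3)
$$
Define $\tilde G$ from $\tilde I$ by the same formula. Writing $x=\Lambda u_j+\xi_x$ for $x\in C_j$, we get
$$
G(\Lambda)=\sum\prod_{j<k}(\Lambda u_{jk})^{2l_jl_k}\int\prod_{j<k}\ \prod_{x\in C_j,\,y\in C_k}\Big(1+\frac{\xi_y-\xi_x}{\Lambda u_{jk}}\Big)^{e(x,y)}\prod_jd\mu_j. \eqno(3.4)
$$
Here $\mu_j$ is the measure with density $\prod_{x<y}(\xi_y-\xi_x)^{e(x,y)}\prod_xe^{-\xi_x}$, with products over $C_j$. Its variables are the ordered positive $\xi$'s of the free points, and the marked point has $\xi=0$. The integral in (3.4) is restricted by
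$$
\xi_x<\Lambda u_{j,j+1}\qquad(x\in C_j,\ j<N). \eqno(3.5)
$$
The same formula holds for $\tilde G$, with the pure exponents and weight, without the sum and with all $l_j=0$.

\subsection{Large $\Lambda$}

Let us drop (3.5) and sum $\mu_j$ over all type patterns with $l_j=l$. The result is a product of two unnormalized Laguerre ensembles with indices $\beta_i$, sizes $n_i$ and weights $\xi^{s_i-1}e^{-\xi}$, where
$$
n_1=q+l-\tau_j,\quad n_2=p-1-l+\tau_j,\quad s_1=1+\sigma_j+2\kappa_1\tau_j,\quad s_2=1+\sigma_j+2\kappa_2(1-\tau_j).
$$
By the Laguerre case of Selberg's integral~\cite{F2010}, its mass is
$$
Z_j(l)=L(n_1,\kappa_1,s_1)L(n_2,\kappa_2,s_2),\qquad L(n,\kappa,s)=\prod_{i=1}^n\frac{\Gamma(i\kappa)\Gamma(s+(i-1)\kappa)}{\Gamma(\kappa)}. \eqno(3.6)
$$
Put $Z=Z_0(\frac12)\prod_{j\ge1}Z_j(0)$, and let $\tilde Z$ be the product of the masses of the pure clusters.

\begin{lemma}
As $\Lambda\to+\infty$, there are asymptotic expansions
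$$
G/Z\sim1+\sum_{m\ge1}c_m(p,q)\Lambda^{-m},\qquad \tilde G/\tilde Z\sim1+\sum_{m\ge1}\tilde c_m(p,q)\Lambda^{-m}.
$$
For fixed $N,u,\sigma,\tau$, each $c_m$ and $\tilde c_m$ is a rational function of $(p,q)$ without poles in $p,q>0$. These functions give the coefficients for all positive integers $p,q$, coprime or not.
\end{lemma}

\begin{proof}
The integrand in (3.4) is bounded by a polynomial in $\xi$ times $e^{-\sum\xi_x}$. So, for a small $\delta>0$, the region where some $\xi_x>\delta\Lambda$ contributes an exponentially small amount. We may therefore expand the binomials by Taylor's formula and integrate term by term without the restriction (3.5).

The logarithm of the product of binomials is a series in $1/\Lambda$. Its coefficients are polynomials in $\kappa_1,\kappa_2$ and in the power sums $T_m=\sum\xi^m$, $m\ge0$, of the $2(N+1)$ Laguerre ensembles. In a Laguerre ensemble with parameters $(n,\kappa,s)$ one has $T_0=n$, and integration by parts gives, for any monomial $f$ in the power sums,
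$$
\langle T_{m+1}f\rangle=\Big\langle\Big(\kappa\sum_{i=0}^mT_iT_{m-i}+\big(s+m-\kappa(m+1)\big)T_m\Big)f+\sum_i\xi_i^{m+1}\prt_if\Big\rangle .
$$
By induction on the degree, all joint moments of power sums are polynomials in $(n,\kappa,s)$. Hence the terms of (3.4) with a given vector $(l_j)$ contribute
$$
\Lambda^{1/4-\sum l_j^2}\prod_{j<k}u_{jk}^{2l_jl_k}\prod_jZ_j(l_j)
$$
times a series $1+O(1/\Lambda)$ whose coefficients are polynomials in $p,q,\kappa_1,\kappa_2$. The power of $\Lambda$ is zero for the vector $(\frac12,0,\dots,0)$ and is a negative integer for all other vectors. Only finitely many vectors matter at each order.

It remains to examine $\prod Z_j(l_j)/Z$. We have
$$
(n_1+1)\kappa_1-n_2\kappa_2=l+1-\tau_j,\qquad (s_1+n_1\kappa_1)-(s_2+(n_2-1)\kappa_2)=l+\tau_j .
$$
For $l\ge-\frac12$ both numbers are nonnegative integers. With $(z)_k=z(z+1)\cdots(z+k-1)$, eq.~(3.6) then gives
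$$
\frac{Z_j(l+1)}{Z_j(l)}=\frac{\Gamma(\kappa_2)}{\Gamma(\kappa_1)}\,(n_2\kappa_2)_{l+1-\tau_j}\,\big(s_2+(n_2-1)\kappa_2\big)_{l+\tau_j}. \eqno(3.7)
$$
For $l\le\frac12$ the ratio $Z_j(l-1)/Z_j(l)$ is given by the same formula with the two types interchanged. The factors $\Gamma(\kappa_2)/\Gamma(\kappa_1)$ cancel in $\prod Z_j(l_j)/Z$, because $\sum l_j$ is fixed. So this ratio is a polynomial in $p,q,\kappa_1,\kappa_2$.

For given $p,q$, some vectors $(l_j)$ do not occur in (3.4), since they would require $n_1<0$ or $n_2<0$. But when $n_2=0$, the right-hand side of (3.7) contains the factor $(0)_p=0$, and similarly for $n_1$. Thus the polynomial vanishes for these vectors, and we may sum over all $(l_j)$ regardless of $p,q$. This proves the claim for $G$.

For $\tilde G$ there is a single term, and after the rescaling $\xi\to\xi/(1+\kappa)$ only the statement about moments is needed.
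\end{proof}

Integrating out the smallest point shows that $L(n-1,\kappa,1+2\kappa)=nL(n,\kappa,1)$. Therefore, if $j\ge1$ and $\sigma_j=0$,
$$
Z_j(0)=q^{\tau_j}p^{1-\tau_j}\,L(q,\kappa_1,1)L(p,\kappa_2,1). \eqno(3.8)
$$

\subsection{Small $\Lambda$}

\begin{lemma}
There are constants $b,\tilde b>0$, independent of $u$ and of $\tau_1,\dots,\tau_N$, such that
$$
\lim_{\Lambda\to0+}\Lambda^{N(p-1)(q-1)}G(\Lambda)=b\,I_0(u)\prod_{j<k}u_{jk}^{-\gamma_{jk}},
$$
and the same holds for $\tilde G$ with $\tilde b\,\tilde I_0(u)$ in place of $b\,I_0(u)$.
\end{lemma}

\begin{proof}
Consider the $NM+1$ points in $[a_0,a_N]$. Write the sum of their types as $Nq+\frac12+J$, where $J\in\mathbb Z$. Put $t_x=\tau_x-\kappa_2$. Then $\sum t_x=J+\frac12(\kappa_1-\kappa_2)$ and
$$
t_x^2=(\kappa_1-\kappa_2)t_x+\kappa_1\kappa_2-\tau_x(1-\tau_x).
$$
The product $\tau_x(1-\tau_x)$ is $\frac14$ for $a_0$ and zero for the other points. So by (3.1) the exponents of all pairs of these points add up to
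$$
\kappa_1\kappa_2NM(NM+1)+\Big(\sum t_x\Big)^2-\sum t_x^2+NM\sum\sigma_j=pqN^2+J^2+NM\sum\sigma_j .
$$
We rescale these points by $\Lambda$ in (3.2). Among them $N(M-1)$ are free, and $\sum_{j<k}\gamma_{jk}=pqN(N+1)+NM\sum\sigma_j$. Hence the terms of $G$ with a given $J$ carry the factor $\Lambda^{J^2-N(p-1)(q-1)}$. What remains has a finite limit by dominated convergence, so only $J=0$ contributes.

For $J=0$ the limiting integral is $I_0(u)$ times an integral $b$ over the free points of the last cluster. There are $q$ of them of type $1$ and $p-1$ of type $0$. All other points have collapsed to the origin, and enter $b$ only through their total type and total charge. Hence $b$ does not depend on $u$ or on the $\tau_j$.

In the pure case the rescaling gives the power
$$
N(q-1)+\kappa Nq(Nq+1)+NM\sum\sigma_j-\sum\gamma_{jk}=-N(p-1)(q-1),
$$
and the rest of the argument is the same.
\end{proof}

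\section{Absence of monodromy}

In this section $p$ and $q$ are coprime. The key fact is the following cancellation.

\begin{lemma}
Let $\omega$ be a primitive $m$-th root of unity and $1\le d\le m-1$. Take $m-1+d$ distinct points on a line, each of type $0$ or $1$. For a subset $D$ of $d$ points, let $n(D)$ be the number of its points of type $1$. Let $i_\tau(D)$ be the number of pairs $x>y$, both of type $\tau$, with $x\in D$ and $y\notin D$. Then
$$
\sum_D\omega^{\,n(D)+i_1(D)-i_0(D)}=0. \eqno(4.1)
$$
\end{lemma}

\begin{proof}
Let there be $A$ points of type $1$ and $B$ of type $0$. Group the subsets by the numbers $k,k'$ of points of types $1,0$ outside $D$. In terms of Gaussian binomial coefficients, the sum is
$$
\omega^A\sum_{k+k'=m-1}\omega^{-k}\gb{A}{k}_\omega\gb{B}{k'}_{1/\omega}.
$$
On the other hand, by the Gauss binomial theorem,
$$
\prod_{i=-B}^{A-1}(1+\omega^iz)=\sum_{k,k'}\omega^{k(k-1)/2-k'(k'+1)/2}\gb{A}{k}_\omega\gb{B}{k'}_{1/\omega}z^{k+k'}.
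$$
For $k+k'=m-1$ the exponent of $\omega$ equals $(m-1)k-m(m-1)/2$. So our sum is a multiple of the coefficient of $z^{m-1}$ in the product. Any $m$ consecutive factors multiply to $1-(-z)^m$. The remaining factors form a polynomial of degree $d-1<m-1$. Hence this coefficient is zero.
\end{proof}

\begin{lemma}
The functions $G$ and $\tilde G$ are Laurent polynomials in $\Lambda$.
\end{lemma}

\begin{proof}
For $\Lambda\in\mathbb C\setminus\mathbb R$, let $G^*(\Lambda)$ be the right-hand side of (3.4) {\it without} the restriction (3.5), with principal branches of the binomials. The exponents $2l_jl_k$ are integers. The base of each binomial is either nonreal or equal to $1$, and $e(x,y)\ge0$. Hence $G^*$ is analytic and
$$
|G^*(\Lambda)|\le C\,(|\Lambda|+|\Lambda|^{-1})^C. \eqno(4.2)
$$
By dominated convergence, $G^*$ extends continuously to $\mathbb R\setminus\{0\}$ from each side. We show that the two boundary values agree, and that they equal $G$ for $\Lambda>0$. Then $G^*$ is analytic in $\mathbb C\setminus\{0\}$ by Morera's theorem, and (4.2) makes it a Laurent polynomial.

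Let $\Lambda\ne0$ be real, and place each $x\in C_j$ at the position $\Lambda u_j+\xi_x$. Order the clusters by their marked points. The order is $C_0,\dots,C_N$ for $\Lambda>0$ and the reverse for $\Lambda<0$. The clusters may now overlap. Call a pair of points from different clusters an {\it inversion} if the point of the earlier cluster lies to the right of the other one. The base of a binomial is negative exactly for inversions. So the boundary value of the integrand, including the powers of $\Lambda u_{jk}$, is the product of three factors:
\begin{itemize}
\item[(i)] its modulus, which is $\prod|x-y|^{e(x,y)}\prod e^{-x}$ over all points, times a function of $\Lambda$ and $u$;
\item[(ii)] a phase $e^{\pi i\epsilon e(x,y)}$ for each inversion, where $\epsilon=\pm1$ depends only on the sign of $\Lambda$ and on the side of approach;
\item[(iii)] for $\Lambda<0$ only, the sign $(-1)^{\sum_{j<k}2l_jl_k}=(-1)^{1/2-l_0}$.
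\end{itemize}

Let $C,C'$ be consecutive clusters in our order, and let $a'$ be the marked point of $C'$, of type $\tau'$. Suppose that a set $D$ of $d\ge1$ points of $C$ lies to the right of $a'$. Note that $d\le M-1$. Fix the positions and types of all points, and sum over all ways of choosing $D$ among the $M-1+d$ points of $C\cup C'$ to the right of $a'$. This changes neither the modulus nor the inversions involving other clusters.

Put $\omega=e^{2\pi i\epsilon\kappa_1}=e^{-2\pi i\epsilon\kappa_2}$, a primitive $M$-th root of unity. The inversions between $D$ and the free points of $C'$ give $\omega^{i_1(D)-i_0(D)}$. By (3.1), the inversions between $D$ and $a'$ give a constant times $((-1)^{2\tau'}\omega)^{n(D)}$. The sign $(-1)^{2\tau'}$ is negative only if $C'=C_0$. This happens only for $\Lambda<0$, and then it is cancelled by (iii), since $l_0+n(D)$ is constant. In all other cases (iii) is absent or constant. So the sum vanishes by Lemma 3.

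Apply this to the first two clusters, then to the second and third, and so on. Each step leaves the clusters already treated unchanged. Only the configurations in which every cluster lies to the left of the next marked point remain. They have no inversions, so their contribution does not depend on $\epsilon$. For $\Lambda>0$ they are the configurations allowed by (3.5), and $G^*=G$.

For $\tilde G$ the argument is the same, with all points of one type, $m=q$ and $\omega=e^{2\pi i\epsilon p/q}$. If $q=1$ there are no free points and $\tilde G=1$.
\end{proof}

\section{Equality of the cluster integrals}

\begin{proposition}
Let $p$ and $q$ be coprime. Then $G/Z=\tilde G/\tilde Z$, and
$$
I_0(a)=K\,\tilde I_0(a), \eqno(5.1)
$$
where $K>0$ does not depend on $a$. If $j\ge1$ and $\sigma_j=0$, then $K$ depends on $\tau_j$ only through a factor $q^{\tau_j}p^{1-\tau_j}$.
\end{proposition}

It suffices to prove the first statement. Indeed, (5.1) then follows from Lemma 2 with $K=Z\tilde b/(\tilde Zb)$, and the last statement follows from (3.8).

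\subsection{Case $q=1$}

By Lemma 4, $G$ is a Laurent polynomial. It tends to $Z$ as $\Lambda\to+\infty$ by Lemma 1, and it is bounded as $\Lambda\to0+$ by Lemma 2. So $G=Z$ identically. Since $\tilde G=\tilde Z=1$, the proposition holds in this case, and $I(a)=Z\tilde I(a)$.

\subsection{Case $q$ divides $p$}

Now let $(p,q)=(kq,q)$ with positive integers $k,q$. These pairs are not coprime for $q>1$, but Lemma 1 applies to them. The numbers $\kappa,\kappa_1,\kappa_2$ are the same as for $(k,1)$.

Apply section 5.1 to the pair $(k,1)$ with $(N+1)q$ marked points, numbered from $0$. Give the point number $jq$ the type $\tau_j$ and the charge $\sigma_j$, and give the other marked points charge $0$. Integrate over these other marked points and sum over their types. Each remaining marked point is then followed by $q(k+1)-1=M-1$ free points on the mixed side, and by $q-1$ on the pure side. The total type is $(N+1)q+\frac12$. So we obtain exactly the integrals $I$ and $\tilde I$ for the pair $(kq,q)$, and they are proportional. By Lemma 1,
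$$
c_m(kq,q)=\tilde c_m(kq,q)\qquad\text{for all } m,k,q\ge1. \eqno(5.2)
$$

\subsection{General case}

A rational function of $(k,q)$ which vanishes at all pairs of positive integers is zero. So (5.2) gives $c_m=\tilde c_m$ identically. Thus $G/Z$ and $\tilde G/\tilde Z$ have the same asymptotic expansion for all $p,q$. For coprime $p,q$ both are Laurent polynomials by Lemma 4, hence they are equal. This proves Proposition 1. \qed

\section{Finite ensembles}

It is enough to treat coprime $p,q$. Multiplying both by $g$ amounts to replacing $N$ by $gN$ and then applying $D_g$ or $\alt_g$ to both sides.

\subsection{Jacobi, Laguerre and Gaussian cases}

In (5.1) take
$$
a_0=0,\quad a_N=1,\quad \tau_N=1,\quad \sigma_0=\sigma,\quad \sigma_N=\rho,\quad \sigma_1=\dots=\sigma_{N-1}=0,
$$
with $\sigma,\rho\ge0$. The interval $(0,1)$ then contains $qN-1$ points of type $1$ and $pN$ points of type $0$. Their interaction with $a_0$ and $a_N$ produces the Jacobi weights $w_1$ and $w_2$ of Theorem 2. The points $a_1,\dots,a_{N-1}$ have the numbers $M,2M,\dots,(N-1)M$ among them.

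So, up to normalization, $I_0$ is the joint density of the positions and types of the points kept on the left-hand side of (2.3). Likewise $\tilde I_0$ is the density of the right-hand side. Proposition 1 now gives both statements of Theorem 2.

Expectations of bounded functions of the points and their types are analytic in $\sigma$ and $\rho$ as long as the weights are integrable. This extends the result to the stated range. The Laguerre case follows by the substitution $x\to x/\rho$ with $\rho\to\infty$. The Gaussian case follows by the substitution $x\to\frac12(1+x/\sqrt\rho)$ with $\sigma=\rho\to\infty$. In both limits the normalized densities (1.1) converge in $L^1$, by dominated convergence. Theorem 2 is proved.

\subsection{Circular case}

We wind the half-line around the circle. In (5.1) take $a_0=0$ and $\sigma_1=\dots=\sigma_N=0$. Apart from $a_0$, there are $qN$ points of type $1$ and $pN$ of type $0$. Fix $c>0$, and let $\lambda>0$ be so small that
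$$
\sigma_0=c/\lambda-1-pqN/M\ge0 .
$$
Substitute $x=e^{-\lambda t}$ and multiply (5.1) by $a_1\cdots a_N$. Up to a constant, $I_0$ becomes
$$
H=\sum\int\prod_{t<t'}\Big(2\sinh\frac{\lambda(t'-t)}2\Big)^{e(t,t')}\prod_te^{-ct}. \eqno(6.1)
$$
The marked points are now $\theta_1<\dots<\theta_N$. There are $M-1$ free points in each $(\theta_j,\theta_{j+1})$, where $\theta_{N+1}=\infty$. The exponent is $\beta_1$ for two points of type $1$, $\beta_2$ for two points of type $0$, and $0$ otherwise. In the same way $\tilde I_0$ becomes the integral $\tilde H$ with $q-1$ free points per interval, exponent $\beta$ and weight $e^{-(1+\kappa)ct}$. By Proposition 1,
$$
H\ \text{ and }\ \tilde H\prod_jq^{\tau_j}p^{1-\tau_j}\ \text{ are linearly dependent as functions of }(\theta,\tau). \eqno(6.2)
$$
This means that certain $2\times2$ determinants vanish, so it is preserved by analytic continuation and by limits.

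Write $(2\sinh(\lambda s/2))^e=\exp(e\lambda s/2)\,(1-\exp(-\lambda s))^e$. For a small $\delta>0$, both integrals are analytic in the strip $0<\operatorname{Re}\lambda<\delta$ and continuous up to the imaginary axis. Hence (6.2) holds at $\lambda=i$. There the pair factor is, up to a constant phase,
$$
|2\sin(s/2)|^{e}\,\exp\big(\pi ie\lfloor s/2\pi\rfloor\big),\qquad s=t'-t. \eqno(6.3)
$$
Assume $\theta_N<\theta_1+2\pi$. We claim that at $\lambda=i$ one can replace $\theta_{N+1}=\infty$ by $\theta_{N+1}=\theta_1+2\pi$, at the cost of a nonzero factor independent of $(\theta,\tau)$.

Let $W$ be the set of free points in $(\theta_N,\infty)$. Write them as $t=t^0+2\pi k$, with $t^0\in(\theta_N,\theta_N+2\pi)$ and integers $k\ge0$. Put $\omega=e^{2\pi i\kappa_1}$ and $z=e^{-2\pi c}$. For $t^0_1<\dots<t_n^0<t_1^0+2\pi$, the sum
$$
S_n(z)=\sum_{k_1,\dots,k_n\ge0}z^{\sum k_i}\prod_{i<j}\omega^{\lfloor|t_i-t_j|/2\pi\rfloor}
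$$
does not depend on the $t_i^0$. Its terms with $k_1=0$ give $S_{n-1}(\omega z)$. The other terms give $zS_n(z)$, as one sees by replacing $t_1^0$ with $t_1^0+2\pi$. Hence $S_n(z)=\prod_{i=0}^{n-1}(1-\omega^iz)^{-1}$.

Suppose that $W$ has $n$ points of type $1$ and $n'=M-1-n$ of type $0$. Each turn of a point of type $1$ also picks up the phase $\omega^{qN-n}$ from the points outside $W$. For type $0$ the same holds with $\omega^{-1}$, $pN$ and $n'$. Since $\omega^{-pN}=\omega^{qN}$, summation over all the $k$'s gives the factor
$$
\prod_{i=1}^{n}\frac1{1-z\omega^{qN-i}}\ \prod_{i=1}^{n'}\frac1{1-z\omega^{qN+i}}=\prod_{i=1}^{M-1}\frac1{1-z\omega^{qN+i}}, \eqno(6.4)
$$
which is nonzero and does not depend on $n$.

We are left with $W\subset(\theta_N,\theta_N+2\pi)$. Move the points of $W$ which exceed $\theta_1+2\pi$ back by $2\pi$. By (6.3), each moved point carries a factor $z$. It also carries a phase $\omega$ (type $1$) or $\omega^{-1}$ (type $0$) for each point outside $W$ which has the same type and lies to its left.

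If some point was moved, let $(\theta_j,\theta_{j+1})$, $j<N$, be the last interval which contains moved points, and let $D$ be the set of moved points in it. Fix all positions and types, and sum over the choice of $D$ among the $M-1+|D|$ free points of this interval. The segment $[\theta_1,\theta_j]$ contains $(j-1)M+1$ points outside $W$, and together they contribute a constant times $\omega^{n(D)}$. The points inside the interval contribute $\omega^{i_1(D)-i_0(D)}$. So the sum vanishes by Lemma 3, and the claim is proved. The proof for $\tilde H$ is the same, with one type and with $q$ in place of $M$.

Thus (6.2) holds for the integrals with $\theta_{N+1}=\theta_1+2\pi$ and the pair factors $|2\sin(s/2)|^e$. As $c\to0$, these become the unnormalized densities of the two sides of (2.2), the first one jointly with the types. Theorem 1 is proved.

\section{Hard edge, soft edge and bulk limits}

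Superposition and decimation are continuous for the three kinds of convergence listed in section 2, if points are counted with multiplicity. So we only have to match the scalings.

For the hard edge, put $\sigma+1=pq\nu/M$ in the Laguerre case of Theorem 2. The powers of $x$ in $w_1,w_2,w$ become
$$
\kappa_1(q\nu+1)-1,\qquad \kappa_2(p\nu+1)-1,\qquad \kappa(q\nu+1)-1,
$$
and the condition on $\sigma$ becomes $\nu>-1/\max(p,q)$. The exponential factors take the standard form after the points are divided by $\kappa_1$, $\kappa_2$ and $\kappa/(1+\kappa)=\kappa_1$, respectively. Hence the three ensembles, multiplied by $pqMN$, converge to $p^2\B_{\beta_1,q\nu}$, $q^2\B_{\beta_2,p\nu}$ and $p^2\B_{\beta,q\nu}$. This gives (2.4).

For the soft edge, use the Gaussian case. The two sides of (2.3) have $MN-1$ and $qN-1$ points before decimation, so the same points are kept if one counts from the top. All three ensembles have their edge at $X(1+O(1/N))$, where $X=\sqrt{2pqN/M}$. In the variable $2(pqN)^{2/3}(x/X-1)$ they converge to $p^{2/3}\A_{\beta_1}$, $q^{2/3}\A_{\beta_2}$ and $p^{2/3}\A_\beta$. This gives (2.5).

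Finally, (2.6) follows from Theorem 1 after multiplying the angles by $pqN$. Theorem 3 is proved.

\section{Absence of other superposition identities}

We prove the ``only if'' part of Theorem 4 by comparing the probabilities of tight groups of points. Assume (2.9), and put $\kappa_i=\beta_i/2$, $\kappa=\beta/2$ and $p=\kappa q$. So far $p$ is only a positive real number. Let
$$
\Phi(z,x)=\frac{\Gamma(1+z+x)}{\Gamma(z-x)}.
$$
The $m$-point correlation function of $\CE_{2\kappa,n}$ is $\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^{2\kappa}$ times a continuous function. By the Morris integral~\cite{F2010}, the value of this function on the diagonal is
$$
C(m,\kappa)\prod_{j=0}^{m-1}\Phi(\kappa n,j\kappa), \eqno(8.1)
$$
where $C(m,\kappa)>0$ does not depend on $n$.

For $1\le k<N$, consider the expected number of runs of $k+1$ consecutive kept points which span an arc shorter than $\varepsilon$. On the left-hand side of (2.9) it is $1/M$ times the expected number of such runs of $kM+1$ points of the superposition. To leading order as $\varepsilon\to0$, we may count all subsets of $kM+1$ points instead of runs, because an extra point costs at least a factor $\varepsilon$. Subsets with $m_i$ points from the $i$-th ensemble contribute asymptotically
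$$
\varepsilon^{\,kM+\sum\kappa_im_i(m_i-1)}
$$
times the product of the corresponding factors (8.1), times a positive constant independent of $N$. The same applies to the right-hand side. Comparing the powers of $\varepsilon$, we get
$$
kM+\min\sum_i\kappa_im_i(m_i-1)=kq+kp(kq+1), \eqno(8.2)
$$
where the minimum is over $0\le m_i\le n_iN$ with $\sum m_i=kM+1$.

Letting $N\to\infty$ and then $k\to\infty$ in (8.2) gives $M^2/\sum\kappa_i^{-1}=pq$. Taking $k=N-1\to\infty$ gives $\sum\kappa_in_i^2=pq$. Thus equality holds in the Cauchy-Schwarz inequality $M^2\le\sum\kappa_in_i^2\cdot\sum\kappa_i^{-1}$. So all the products $\kappa_in_i$ have a common value $c$, and $cM=pq$.

Now take $k=1$. Raising $m_i$ by one increases the sum in (8.2) by $2cm_i/n_i$. Hence the minimum is attained exactly at the $r$ vectors obtained from $(n_1,\dots,n_r)$ by raising one entry by one. Eq.~(8.2) becomes
$$
M=p+q+(r-2)c,\qquad\text{so that}\qquad \frac1c=\frac{M}{pq}\ge\frac1p+\frac1q . \eqno(8.3)
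$$
The $r$ minimizing vectors give the same dependence on $N$. Comparing the leading coefficients, we obtain for all $N\ge2$
$$
\Phi(cN,c)\prod_{i=1}^r\prod_{j=0}^{n_i-1}\Phi\Big(cN,\frac{jc}{n_i}\Big)=\text{const}\cdot\prod_{j=0}^{q}\Phi\Big(pN,\frac{jp}{q}\Big). \eqno(8.4)
$$

In Stirling's series for $\ln\Phi(cN,x)$, the coefficients of $\ln N,N^{-1},N^{-2},\dots$ are fixed nonzero multiples of $c^{1-m}(B_m(1+x)-B_m(-x))$, $m=1,2,3,\dots$, where $B_m$ are the Bernoulli polynomials. The exponential generating function of these numbers is
$$
t\,\frac{v^{-x/c}-v^{(1+x)/c}}{1-v^{1/c}},\qquad v=e^{-t}.
$$
So the sums of these functions over the factors on the two sides of (8.4) agree. We multiply both sums by $v/t$, subtract $v$ and divide by $1-v$. The result is
$$
\frac{1+f(v)-v^{1+1/c}(f(v)+r-1)}{1-v^{1/c}}=\frac{1-v^{1+1/p+1/q}}{(1-v^{1/p})(1-v^{1/q})},\qquad f(v)=\sum_{i=1}^r\frac{v^{1/n_i}}{1-v^{1/n_i}}. \eqno(8.5)
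$$

For $x>0$, the coefficient of $v^x$ in $f$ is $h(x)=\#\{i:n_ix\in\mathbb Z\}$. Let $R(x)$ be the number of ways of writing $x=j/p+j'/q$ with integers $j,j'\ge0$. By (8.3) and (8.5),
$$
h(x)=R(x)-R(x-1/c),\qquad 0<x<1+\frac1p+\frac1q . \eqno(8.6)
$$
Put $\delta=\min(1/p,1/q)$. Then $h(1)=r$ and $h(1+\delta)=h(\delta)=R(\delta)$. Also $R(x+\delta)-R(x)\in\{0,1\}$ for every real $x$. Subtracting (8.6) at $x=1$ from (8.6) at $x=1+\delta$, we find
$$
R(\delta)-r\ \ge\ R(1+\delta)-R(1)-1 .
$$
If $p\ne q$, then $R(\delta)=1$ and the right-hand side is at least $-1$. If $p=q$, then $R(\delta)=2$ and the right-hand side is $0$. In both cases $r=2$.

Now (8.3) gives $n_1+n_2=p+q$, so $p$ is an integer. The smallest $x$ with $h(x)>0$ is $1/\max(n_1,n_2)$, and by (8.6) it equals $\delta$. Hence, up to order, $n_1=q$ and $n_2=p$. Finally $\kappa_i=c/n_i$ and $c=pq/M$ give (2.1). Theorem 4 is proved.

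\section{Conclusions}

The superposition theorem linking $\beta=1$ and $\beta=2$ turns out not to depend on determinantal or Pfaffian structure. It holds for any two rational indices adding up to $2$, and it gives the bilinear relations (2.7) between hard edge distributions at three different values of $\beta$. By Theorem 4, circular ensembles have no identity of this form for irrational $\beta$ or with three or more ensembles superimposed.

Several questions remain open. Our results concern the unspiked limit of eq.~(1.2), and they do not by themselves provide Lax pairs for new values of $\beta$. One would like to have a version with finite spike parameter, relating solutions of quantum Painlev\'e III with different Planck constants. It would also be interesting to realize the identities by an explicit coupling of the tridiagonal matrices or of the limiting random operators.

\end{document}
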